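\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\AT}{\mathrm{AT}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}

\title{Every ferromagnet is a mixture of few high-temperature wells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
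Low-temperature spin systems are widely believed to be mixtures of wells, each of which behaves like a high-temperature system. This has been verified in models whose phases can be found explicitly, while glassy models need exponentially many wells. We prove that subexponentially many wells suffice for all ferromagnets, at every positive temperature and with no assumption on the geometry or the order of the interactions. Precisely, every measure on $\{0,1\}^N$ with the FKG lattice condition and bounded conditional probabilities is a mixture, carrying at most $\eps N$ information about the configuration, of measures which satisfy approximate tensorization of entropy with a constant independent of $N$. The tradeoff between the information and the constant is optimal up to a doubly logarithmic factor. We also partition the state space into rapidly mixing cells with total entropy $\eps N$. As applications, ferromagnets never shatter, and their Glauber dynamics mixes in nearly linear time when started from a random entry of a suitable list of $e^{o(N)}$ configurations. The conclusions extend to Ising models with arbitrary external fields and to the ferromagnetic Potts model on any graph of bounded degree.
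\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A probability measure $\mu$ on $\{0,1\}^N$ is \emph{ferromagnetic} if it satisfies the FKG lattice condition
\begin{equation}\label{eq:lattice}
\mu(x\vee y)\,\mu(x\wedge y)\ \ge\ \mu(x)\,\mu(y)\qquad\text{for all }x,y.
\end{equation}
For $\delta\in(0,\frac12]$, we call $\mu$ a \emph{$\delta$-ferromagnet} if \eqref{eq:lattice} holds, the support $\Omega$ of $\mu$ is connected under single-spin flips, and every nonzero conditional probability $\mu(X_j=a\mid X_S=\xi)$ is at least $\delta$. The last two conditions express that the temperature is positive. It may be arbitrarily low.

For instance, suppose that $\mu\propto e^F$, where $F$ is supermodular and changes by at most $\beta$ when one spin is flipped. Then we may take $\delta=1/(1+e^\beta)$. This covers Ising ferromagnets with bounded local interactions and bounded fields of either sign, the random-cluster model with $q\ge1$ on any graph, and ferromagnetic exponential random graph models (ERGMs). Hard constraints are allowed as well. The hard-core model with fugacity $\lambda$ on a bipartite graph of maximum degree $\Delta$ becomes a $\delta$-ferromagnet, with $\delta=\min\{1,\lambda\}/(1+\lambda)^{\Delta+1}$, once the spins on one side are reversed.

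This article is about the structure that all of these measures share at low temperature.

\subsection{High-temperature and glassy behavior}

A measure $\nu$ satisfies \emph{approximate tensorization of entropy} with constant $K$, written $\AT(K)$, if
\[
\Ent_\nu[f]\le K\sum_{j=1}^N\E_\nu\big[\Ent_\nu[f\mid X_{-j}]\big]\qquad\text{for all }f\ge0 .
\]
Here $\Ent[f]=\E[f\log f]-\E[f]\log\E[f]$, and $X_{-j}$ denotes all spins other than the $j$th. Product measures satisfy $\AT(1)$, and $\AT(K)$ with $K$ independent of $N$ is a standard formulation of high-temperature behavior \cite{CMT,CLV}. It implies that each step of the Glauber dynamics for $\nu$ contracts relative entropy by a factor $1-1/(KN)$. By Herbst's argument it also implies
\begin{equation}\label{eq:conc}
\nu\big[\,|f-\E_\nu f|>\lambda\,\big]\le2\exp\Big(-\frac{2\lambda^2}{K\|v\|_2^2}\Big)
\end{equation}
whenever changing the $j$th spin changes $f$ by at most $v_j$.

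At the opposite extreme are \emph{shattered} measures. Their mass is spread over exponentially many sets, each of exponentially small probability and each a trap for the dynamics. Shattering, also called dynamical replica symmetry breaking, occurs in random constraint satisfaction problems \cite{AC} and in Gibbs measures built from error-correcting codes \cite{PSBRK}.

Whether ferromagnets can be glassy was debated for a long time in the case of the random field Ising model. Krzakala, Ricci-Tersenghi, and Zdeborov\'a \cite{KRZ} bounded its spin glass susceptibility by its ferromagnetic susceptibility, and Chatterjee \cite{Cha} proved that its overlap concentrates on $\mathbb Z^d$. Such static results do not exclude shattering, which is invisible to two-point functions. This is pointed out in \cite[note 32]{KRZ}, where the dynamical scenario is set aside only for finite-dimensional systems and for the Bethe lattice.

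\subsection{Decompositions of low-temperature measures}

Winstein \cite{Win} records the folklore belief that low-temperature systems can be understood as mixtures of high-temperature ones. He establishes it for ERGMs in the sense of concentration, using the metastable mixing theorem of \cite{BNN}. Mixing within a phase is also known for the Curie--Weiss model \cite{LLP}, for the Ising model on tori \cite{GhS}, and, in recent work, for several models on random regular graphs \cite{PS,GaS}. Mixture decompositions are available for Hamiltonians of low complexity or approximately low rank \cite{EG,KLV}. All of these results rest on a description of the phases or on mean-field structure. For general ferromagnets there is now a subexponential approximate counting algorithm \cite{LY}, but we know of no earlier result giving rapidly mixing wells.

There are also decompositions of \emph{arbitrary} measures into $e^{o(N)}$ pieces. The pieces have small covariances \cite{Mon,Eld}, or concentrate Lipschitz functions at the macroscopic scale $o(N)$ \cite{Aus}. These theorems apply to shattered measures too, so they cannot give rapid mixing (see Proposition \ref{prop:sharp}).

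\subsection{Statement of results and some proof ideas}

We identify a finite mixture $\mu=\sum_wp_w\mu_w$ with a pair $(W,X)$, where $W$ has law $(p_w)$ and $X\sim\mu_W$ given $W$. We measure its size by the mutual information $I(W;X)$. If $I(W;X)=o(N)$, then $e^{o(N)}$ of the components suffice to approximate $\mu$ to within $o(1)$ in total variation (Lemma \ref{lem:cover}).

\subsubsection{Decomposition theorem}

\begin{theorem}[Informal, see Theorem \ref{thm:main}]\label{thm:main_informal}
For every $\delta$ and every $\eps\in(0,\frac12)$ there is a constant $K=\exp\big(O_\delta(\eps^{-1}\log\eps^{-1})\big)$ such that the following hold for every $N$ and every $\delta$-ferromagnet $\mu$ on $\{0,1\}^N$.
\begin{enumerate}[label=(\alph*)]
\item The measure $\mu$ is exactly a mixture, with $I(W;X)\le\eps N$, of measures which all satisfy $\AT(K)$.
\item The state space has a partition of entropy at most $\eps N$ such that the lazy Glauber dynamics confined to any cell mixes in $O_\delta(K^2N^2)$ steps from every starting point. A step of the stationary dynamics changes cell with probability at most $\eps/K$.
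\end{enumerate}
\end{theorem}

In particular, every component in (a) obeys \eqref{eq:conc}. This is the fluctuation scale $\|v\|_2$ which \cite{Win} expects inside a well. If $K$ grows with $N$, however slowly, then $e^{o(N)}$ wells suffice. Critical points and phase coexistence need no separate treatment.

The theorem does not replace the model-specific results above, which use a bounded number of explicit wells. Our wells are defined by a variational problem, and for bounded $K$ the unconfined dynamics may move between them. In this generality many wells are needed: we use information $O_\delta(N\log\log K/\log K)$, and some ferromagnets require $\Omega(N/\log K)$ (Proposition \ref{prop:sharp}).

\subsubsection{Applications}

\begin{theorem}[Informal, see Corollaries \ref{cor:shatter} and \ref{cor:forget}]
Consider any sequence of $\delta$-ferromagnets with $N\to\infty$.
\begin{enumerate}[label=(\alph*)]
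\item There is no shattering. Any family of disjoint sets, each having probability $e^{-\Omega(N)}$ and one-step escape probability $o(1)$, has total mass $o(1)$.
\item For any $s_N\to\infty$ there is a list of $e^{o(N)}$ configurations such that the ordinary Glauber dynamics, started from a uniformly random entry, is within $o(1)$ of $\mu$ in total variation after $s_NN$ steps.
\end{enumerate}
\end{theorem}

Neither bounded fields nor monotonicity of the spins themselves is essential.

\begin{theorem}[Informal, see Theorem \ref{thm:ext}]
The mixture decomposition, with some $K=K(\eps)$, and both applications also hold for Ising ferromagnets with total coupling $O(N)$ and arbitrary external fields, and for the ferromagnetic Potts model on graphs of bounded degree.
\end{theorem}

For the random field Ising model, this excludes on arbitrary graphs the dynamical glass phase which the bound of \cite{KRZ} does not reach.

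\subsubsection{Some proof ideas}

Everything follows from one inequality. For a random variable $W$ coupled to $X\sim\mu$, we show that
\begin{equation}\label{eq:II}
2\,I(W;X)\le\eps N+K\sum_{j=1}^NI(W;X_j\mid X_{-j}).
\end{equation}
In words, a quantity which is insensitive to single spins cannot hold an extensive amount of information about a ferromagnet. The wells are then found by maximizing the information minus a multiple of the sensitivity.

To prove \eqref{eq:II} we compare two estimates on the magnetization $M=\sum_jX_j$. First, an increasing function which relaxes slowly must have a large covariance with $M$. If it did not, a short monotone path of typical configurations would lead across its bottleneck. So if a positive fraction of the spins remember their initial values for a long time, then $\Var(M)/N$ is large. Second, after a small random fraction $\theta$ of the spins is revealed, the conditional variance of $M$ is $O(N/\theta)$. Hence these few spins already determine almost everything that the dynamics can remember.

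Several ingredients are familiar. Revealing random spins is the pinning method \cite{Mon}, and our variance bound is the linear estimator argument of \cite{EM}. The sequential monotone coupling is the one used in \cite{DRT}. The variational construction is in the spirit of expander decompositions \cite{KVV} and of \cite{Aus}. Static criteria for relaxation, based on point-to-set correlations on graphs of bounded degree, appear in \cite{MS}. The main new steps are Lemma \ref{lem:barrier} and Proposition \ref{prop:marginals}, which use no geometry.

\subsection{Outline of the paper}

Section \ref{sec:review} collects preliminaries. Section \ref{sec:general} derives decompositions from \eqref{eq:II} for general measures. Section \ref{sec:proof} proves \eqref{eq:II} for ferromagnets. Section \ref{sec:apps} contains the applications and the lower bounds.

\section{Review of ferromagnets, dynamics, and information}\label{sec:review}

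\subsection{Monotonicity}

Let $\mu$ be a $\delta$-ferromagnet. A \emph{pinning} of $\mu$ is the conditional law of the remaining spins given an event $\{X_S=\xi\}$ of positive probability. We use two classical consequences of \eqref{eq:lattice} \cite{FKG,KR}. Under every pinning, increasing functions are nonnegatively correlated (the FKG inequality). Moreover, for $j\notin S$,
\begin{equation}\label{eq:mono}
\mu(X_j=1\mid X_S=\xi)\ \text{ is increasing in $\xi$, among $\xi$ of positive probability.}
\end{equation}
The next lemma is needed only when there are hard constraints.

\begin{lemma}\label{lem:order}
The coordinates can be ordered so that $(y_1,\dots,y_k,x_{k+1},\dots,x_N)\in\Omega$ for all $k$ and all $x\le y$ in $\Omega$. Every pinning of $\mu$ is a $\delta$-ferromagnet.
\end{lemma}

\begin{proof}
By \eqref{eq:lattice}, $\Omega$ is closed under $\vee$ and $\wedge$. Take a path of single flips from its least element to its greatest. Replace each point by its join with all earlier points, and delete repetitions. This gives a chain $c_0<c_1<\cdots$ in $\Omega$ which raises one coordinate at a time. Number the coordinates in the order in which they are raised, putting those that are constant on $\Omega$ last. The configuration in the statement is then $x\vee(y\wedge c_k)$, or $y$ if $k$ exceeds the length of the chain.

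These configurations connect $x$ to $y$ inside any subcube containing both. So every point in the support of a pinning is connected to the greatest element of that support. The other two conditions are inherited by pinnings directly.
\end{proof}

\subsection{Glauber dynamics}

For any measure $\mu$ on $[q]^N$, let $P$ be the Glauber kernel, which resamples a uniformly chosen spin from its conditional law. Write $Q(A,A')=\sum_{x\in A,\,y\in A'}\mu(x)P(x,y)$.

For a $\delta$-ferromagnet we also use the generator $L=N(P-\mathrm{Id})$ and the semigroup $T_s=e^{sL}$. By \eqref{eq:mono}, $T_s$ preserves increasing functions on $\Omega$. Let $p_j(x)=\mu(X_j=1\mid X_{-j}=x_{-j})$. Let $x^{+j}$ and $x^{-j}$ be $x$ with the $j$th spin set to $1$ and $0$. Put $\partial_jf(x)=f(x^{+j})-f(x^{-j})$ if both lie in $\Omega$, and $\partial_jf(x)=0$ otherwise. Both $p_j$ and $\partial_jf$ depend only on $x_{-j}$, and
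\begin{equation}\label{eq:gen}
Lf(x)=\sum_j(p_j(x)-x_j)\,\partial_jf(x).
\end{equation}
With $|\nabla f|^2=\sum_j(\partial_jf)^2$, the Dirichlet form satisfies
\begin{equation}\label{eq:dirichlet}
\cE(f):=-\E_\mu[fLf]=\sum_j\E_\mu\big[p_j(1-p_j)(\partial_jf)^2\big]\ge\frac\delta2\,\E_\mu|\nabla f|^2 .
\end{equation}

\subsection{Labels and their sensitivity}

Let $X\sim\mu$ take values in $[q]^N$. We write $H$ for Shannon entropy and $\KL$ for relative entropy, with natural logarithms. A \emph{label} is a finite-valued random variable $W$ coupled to $X$ in any way. Its \emph{sensitivity} is
\[
D(W)=\sum_{j=1}^NI(W;X_j\mid X_{-j}).
\]
Let $\mu_w$ be the law of $X$ given $W=w$. Then $D(W)/N$ is the average relative entropy between the single-site update rules of $\mu_W$ and of $\mu$.

\begin{lemma}\label{lem:AT}
The measure $\mu$ satisfies $\AT(K)$ if and only if $I(V;X)\le K\,D(V)$ for every label $V$.
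\end{lemma}

\begin{proof}
With $f_v=\P[V=v\mid X]$ we have $I(V;X)=\sum_v\Ent[f_v]$, and likewise conditionally on $X_{-j}$. This gives one direction. For the other, let $V$ be Bernoulli with parameter $sf(X)$ and send $s\to0$, using $\Ent[sf]=s\Ent[f]$ and $\Ent[1-sf]=O(s^2)$.
\end{proof}

\begin{lemma}\label{lem:flux}
Let $W$ be the cell containing $X$ in a partition of the support, and let $\gamma=\sum_AQ(A,A^c)$, the sum being over cells. Then $D(W)\le N\sqrt{q\gamma}$. If $\mu(x_j\mid x_{-j})\ge\delta$ for all $j$ and all $x$ in the support, then also $D(W)\le N\gamma/\delta$.
\end{lemma}

\begin{proof}
Let $\pi_j$ be the conditional probability, given $X_{-j}$, of the cell containing $X$. Then
\[
D(W)=\sum_j\E\log(1/\pi_j),\qquad N\gamma=\sum_j\E[1-\pi_j],\qquad \E[1/\pi_j]\le q .
\]
The first bound follows from $\log(1/\pi)\le(1-\pi)/\sqrt\pi$ and the Cauchy--Schwarz inequality. The second follows from $\log(1/\pi)\le(1-\pi)/\pi$ and $\pi_j\ge\delta$.
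\end{proof}

\section{Decompositions via an information inequality}\label{sec:general}

In this section $\mu$ is any probability measure on $[q]^N$. We say that it satisfies the \emph{information inequality} $\II(\eps,K)$ if \eqref{eq:II} holds for every label, that is,
\[
2\,I(W;X)\le\eps N+K\,D(W).
\]

\subsection{A decomposition into mixture components}

\begin{theorem}\label{thm:soft}
If $\mu$ satisfies $\II(\eps,K)$, there is a label $W$ with $I(W;X)\le\eps N$ and $D(W)\le\eps N/K$ such that every $\mu_w$ satisfies $\AT(K)$.
\end{theorem}

\begin{proof}
Define a continuous function on probability measures by $\Psi(\nu)=K\sum_jH_\nu(X_j\mid X_{-j})-H(\nu)$. For any label,
\begin{equation}\label{eq:objective}
I(W;X)-K\,D(W)=\sum_wp_w\Psi(\mu_w)-\Psi(\mu).
\end{equation}
The graph of $\Psi$ is a compact subset of a finite-dimensional space, so its convex hull is compact. Hence some label $W$ maximizes \eqref{eq:objective}, and we may assume that all $p_w>0$.

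Comparison with a constant label gives $K\,D(W)\le I(W;X)$. Together with $\II(\eps,K)$ this gives $I(W;X)\le\eps N$, and then $D(W)\le\eps N/K$.

Now fix $w$ and a label $V$ for the measure $\mu_w$. Refine $W$ by also recording $V$ on the event $\{W=w\}$. By the chain rule, this increases \eqref{eq:objective} by $p_w\big(I(V;X)-K\,D(V)\big)$, computed under $\mu_w$. By maximality the increase is at most zero, so Lemma \ref{lem:AT} applies.
\end{proof}

\subsection{A decomposition into disjoint cells}

The dynamics \emph{confined} to a set $A$ is the chain $P$ with moves out of $A$ rejected. It is reversible for $\mu(\cdot\mid A)$. Its lazy version stays in place with additional probability $\frac12$.

\begin{theorem}\label{thm:hard}
Suppose that $\mu$ satisfies $\II(\eps,K)$ with $K\ge1$, and that $\mu(x_j\mid x_{-j})\ge\delta$ on its support. Then the support has a partition with entropy at most $\eps N$ and with $\gamma\le\delta\eps/K$, such that for every cell $A$ and every $E\subseteq A$,
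\begin{equation}\label{eq:iso}
Q(E,A\setminus E)\ge\frac{\delta}{2KN}\,\mu(E)\log\frac{\mu(A)}{\mu(E)} .
\end{equation}
The lazy dynamics confined to any cell has mixing time $O(K^2N^2/\delta^2)$.
\end{theorem}

\begin{proof}
Choose a partition maximizing $H(W)-KN\gamma/\delta$, in the notation of Lemma \ref{lem:flux}. Comparison with the trivial partition gives $KN\gamma/\delta\le H(W)$. By that lemma and $\II(\eps,K)$ we get $2H(W)\le\eps N+H(W)$, and the bounds on the entropy and on $\gamma$ follow. Splitting $A$ into $E$ and $A\setminus E$ raises $H(W)$ by at least $\mu(E)\log(\mu(A)/\mu(E))$, and raises $\gamma$ by $2Q(E,A\setminus E)$. Maximality gives \eqref{eq:iso}.

For the mixing time we use the theorem of Morris and Peres \cite{MP}. For a lazy chain with stationary law $\pi$, let $\phi(u)$ be the least one-step escape probability, in stationarity, from a set of $\pi$-measure at most $\min\{u,\frac12\}$. The theorem bounds the mixing time by a constant multiple of
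\[
1+\int_{4\min\pi}^{16}\frac{du}{u\,\phi(u)^2}.
\]
By \eqref{eq:iso}, $\phi(u)\ge\frac{\delta}{4KN}\log\max\{1/u,2\}$. The claim follows because $\int_0^{1/2}\frac{du}{u\log^2u}$ is finite.
\end{proof}

\subsection{From information to the number of wells}

The following is a version of Wyner's soft covering lemma \cite{Wyn}.

\begin{lemma}\label{lem:cover}
Suppose that $I(W;X)+1\le\eta^2N$ with $\eta>0$, and let $m=\lceil Ne^{\eta N}\rceil$. There are values $w_1,\dots,w_m$ such that $\frac1m\sum_a\mu_{w_a}$ is within $2\eta$ of $\mu$ in total variation.
\end{lemma}

\begin{proof}
Let $f_w=\mu_w/\mu$ and $R=e^{\eta N}$. We have $\E\log f_W(X)=I(W;X)$, and the negative part of $\log f_W(X)$ has mean at most $1/e$. By Markov's inequality, $\P[f_W(X)>R]\le\eta$.

Sample $w_1,\dots,w_m$ independently from the law of $W$, and split each $f_{w_a}$ according to whether it exceeds $R$. For each fixed $x$, the part below $R$ has variance at most $R$. Therefore
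\[
\E\,\Big\|\frac1m\sum_af_{w_a}-1\Big\|_{L^1(\mu)}\le\sqrt{R/m}+2\eta\le3\eta .
\]
The total variation distance is half of this norm.
\end{proof}

\section{Proof of main theorem}\label{sec:proof}

\begin{theorem}\label{thm:main}
Let $\mu$ be a $\delta$-ferromagnet on $\{0,1\}^N$, let $K\ge16$, and set
\[
\eps_K=\frac{60\log\log K}{\delta^2\log K}.
\]
Then $\mu$ satisfies $\II(\eps_K,K)$. Consequently the conclusions of Theorems \ref{thm:soft} and \ref{thm:hard} hold with $\eps=\eps_K$.
\end{theorem}

The constant $K$ may depend on $N$. Solving $\eps_K\le\eps$ for $K$ gives Theorem \ref{thm:main_informal}.

\subsection{Overview of the proof}

Throughout, $M(x)=\sum_jx_j$, and $B\ge1$ is a parameter which plays the role of a barrier height. Lemma \ref{lem:barrier} bounds the variance of an increasing function by its covariance with $M$ and its Dirichlet form. Proposition \ref{prop:marginals} applies this to the time-evolved spins, and bounds the information that a label holds about individual spins in terms of $\Var(M)$. Finally we apply that bound to random pinnings and sum with the chain rule.

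\subsection{Slow increasing functions move the magnetization}

\begin{lemma}\label{lem:barrier}
For every increasing $g:\Omega\to[0,1]$ and every $B\ge1$,
\[
\Var_\mu(g)\le\frac2B\Cov_\mu(g,M)+Be^{B/\delta}\sqrt{2\cE(g)/\delta}.
\]
\end{lemma}

\begin{proof}
Order the coordinates as in Lemma \ref{lem:order}. Let $\nu=(1+g-\E_\mu g)\,\mu$. This is a probability measure with support $\Omega$, and
\[
\E_\nu g-\E_\mu g=\Var_\mu(g),\qquad\E_\nu M-\E_\mu M=\Cov_\mu(g,M).
\]

\emph{Step 1: a monotone coupling.} Let $a_k(x)$ and $b_k(x)$ be the probabilities, under $\mu$ and $\nu$ respectively, that the $k$th spin is $1$ given that the earlier spins equal $x_{<k}$. The FKG inequality for this pinning gives $a_k\le b_k$. With independent uniform variables $U_1,\dots,U_N$ on $[0,1]$, define recursively
\[
X_k=\mathbf 1\{U_k\le a_k(X)\},\qquad Y_k=\mathbf 1\{U_k\le b_k(Y)\}.
\]
Then $X\sim\mu$ and $Y\sim\nu$. By \eqref{eq:mono} and induction on $k$, we have $a_k(X)\le a_k(Y)\le b_k(Y)$ and $X\le Y$.

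Let $d_k=b_k(Y)-a_k(X)$, which is the probability of a disagreement at $k$ given $U_{<k}$. Both $\sum_kd_k$ and $M(Y)-M(X)$ are nonnegative with mean $\Cov_\mu(g,M)$. So the event
\[
G=\Big\{M(Y)-M(X)\le B,\ \ \sum_kd_k\le B\Big\}
\]
satisfies $\P[G^c]\le\frac2B\Cov_\mu(g,M)$.

\emph{Step 2: the intermediate configurations are typical.} For $\ell\ge0$, let $Z^\ell$ be obtained from $X$ by raising the first $\ell$ coordinates at which $X$ and $Y$ disagree, or all of them if there are fewer than $\ell$. By Lemma \ref{lem:order}, $Z^\ell\in\Omega$. We claim that
\begin{equation}\label{eq:density}
\P[Z^\ell=z,\ G]\le e^{B/\delta}\mu(z)\qquad\text{for all }z\in\Omega.
\end{equation}

Write $Z=Z^\ell$. Then $Z_k=\mathbf 1\{U_k\le c_k\}$, where $c_k=b_k(Y)$ if there are fewer than $\ell$ disagreements before $k$, and $c_k=a_k(X)$ otherwise. In particular $c_k$ is determined by $U_{<k}$. Define
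\[
R_k=\begin{cases}c_k/a_k(Z)&\text{if }Z_k=1,\\(1-c_k)/(1-a_k(Z))&\text{if }Z_k=0.\end{cases}
\]
The numerator is almost surely positive. The denominator is positive because $Z\in\Omega$, so it is at least $\delta$. Since $X\le Z\le Y$, both $c_k$ and $a_k(Z)$ lie in the interval $[a_k(X),b_k(Y)]$, which has length $d_k$. Hence $R_k\le1+d_k/\delta$, and $\prod_kR_k\le e^{B/\delta}$ on $G$.

On the other hand, on the event $\{Z_{<k}=z_{<k}\}$ we have
\[
\E\big[\mathbf 1\{Z_k=z_k\}R_k^{-1}\bigm|U_{<k}\big]\le\mu(z_k\mid z_{<k}),
\]
with equality unless $Z_k=z_k$ has conditional probability zero. Iterating gives $\E[\mathbf 1\{Z=z\}\prod_kR_k^{-1}]\le\mu(z)$, which proves \eqref{eq:density}.

\emph{Step 3: telescoping.} On $G$, the configurations $Z^0,\dots,Z^{\lfloor B\rfloor}$ lead from $X$ to $Y$ by at most one flip at a time. Off $G$ we use $g(Y)-g(X)\le1$. By \eqref{eq:density},
\begin{align*}
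\Var_\mu(g)=\E[g(Y)-g(X)]&\le\P[G^c]+\sum_{\ell=0}^{\lfloor B\rfloor-1}\E\big[|\nabla g|(Z^\ell)\,\mathbf 1_G\big]\\
&\le\frac2B\Cov_\mu(g,M)+Be^{B/\delta}\,\E_\mu|\nabla g| .
\end{align*}
The lemma now follows from \eqref{eq:dirichlet}.
\end{proof}

\subsection{What a label knows about single spins}

\begin{proposition}\label{prop:marginals}
For every label $W$ and every $B\ge1$,
\[
\sum_{i=1}^NI(W;X_i)\le\frac{12\Var_\mu(M)+4N}{\delta B}+e^{4B/\delta}D(W).
\]
\end{proposition}

\begin{proof}
Set $\tau=B^4e^{2B/\delta}/\delta$ and $g_i=T_\tau x_i$, where $x_i$ is the coordinate function. Each $g_i$ is increasing and takes values in $[0,1]$. We show that the $g_i$ are nearly constant, and that $X_i$ and $g_i(X)$ have nearly the same conditional mean given $W$.

\emph{Step 1: the evolved spins.} The spectral theorem gives
\[
\cE(g_i)\le\frac14\sup_{\lambda\ge0}\lambda e^{-2\lambda\tau}\le\frac1{2\tau},\qquad\sum_i\Cov_\mu(g_i,M)=\Cov_\mu(T_\tau M,M)\le\Var_\mu(M).
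\]
Summing Lemma \ref{lem:barrier} over $i$, we obtain
\begin{equation}\label{eq:evolved}
\sum_i\Var_\mu(g_i)\le\frac2B\Var_\mu(M)+\frac{NBe^{B/\delta}}{\sqrt{\delta\tau}}=\frac{2\Var_\mu(M)+N}{B}.
\end{equation}

\emph{Step 2: the conditional means.} Let $\alpha_i=\E[X_i-g_i(X)\mid W]$ and $u_i=\int_0^\tau T_sx_i\,ds$, so that $x_i-g_i=-Lu_i$. Define
\[
r_j=\P[X_j=1\mid X_{-j},W]-p_j(X).
\]
Pinsker's inequality gives $\sum_j\E r_j^2\le D(W)/2$. Using \eqref{eq:gen}, and conditioning the $j$th term on $(X_{-j},W)$, we find
\[
\alpha_i=\sum_j\E\big[r_j\,\partial_ju_i(X)\bigm|W\big].
\]
Each $u_i$ is increasing, so every $\partial_ju_i$ is nonnegative. This lets us sum over $i$ without losing a factor depending on $N$. With $u=\sum_iu_i=\int_0^\tau T_sM\,ds$, the Cauchy--Schwarz inequality and \eqref{eq:dirichlet} give
\[
\sum_i\E|\alpha_i|\le\sum_j\E\big[|r_j|\,\partial_ju(X)\big]\le\sqrt{D(W)\,\cE(u)/\delta}.
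\]
Since $(1-e^{-\lambda\tau})^2/\lambda\le\tau$, the spectral theorem gives $\cE(u)\le\tau\Var_\mu(M)$. Therefore
\begin{equation}\label{eq:alpha}
\sum_i\E|\alpha_i|\le\sqrt{\tau D(W)\Var_\mu(M)/\delta}\le\frac{\Var_\mu(M)}B+\frac{B\tau}{4\delta}D(W).
\end{equation}

\emph{Step 3: conclusion.} Since $|\alpha_i|\le1$, we have $\Var(\E[X_i\mid W])\le2\Var_\mu(g_i)+2\E|\alpha_i|$. If $X_i$ is constant then $I(W;X_i)=0$. Otherwise $\Var(X_i)\ge\delta/2$, and bounding relative entropy by the $\chi^2$ divergence gives $I(W;X_i)\le\frac2\delta\Var(\E[X_i\mid W])$. So \eqref{eq:evolved} and \eqref{eq:alpha} yield
\[
\sum_iI(W;X_i)\le\frac{12\Var_\mu(M)+4N}{\delta B}+\frac{B^5e^{2B/\delta}}{\delta^3}D(W).
\]
Finally, $B^5/\delta^3\le(B/\delta)^5\le e^{2B/\delta}$.
\end{proof}

\subsection{Revealing the spins in a random order}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a label $W$. Let $S$ contain each coordinate with probability $\theta\in(0,1)$, independently of everything else. Define $\Phi(\theta)=\E_S\,I(W;X_S)$. This is a polynomial in $\theta$ with $\Phi(1)=I(W;X)$ and $\Phi(\theta)\le\theta N\log2$. Differentiating and using the chain rule,
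\begin{equation}\label{eq:russo}
\Phi'(\theta)=\frac1{1-\theta}\,\E_S\sum_{i\notin S}I(W;X_i\mid X_S).
\end{equation}

Given $X$, the estimator $\frac N2+\frac1\theta\sum_{i\in S}(X_i-\frac12)$ has mean $M(X)$ and variance $N(1-\theta)/(4\theta)$. The conditional expectation is at least as good an estimator, so
\[
\E\Var(M\mid S,X_S)\le\frac{N(1-\theta)}{4\theta}.
\]

By Lemma \ref{lem:order}, we may apply Proposition \ref{prop:marginals} to the conditional law of $(W,X)$ given $(S,X_S)$. On average there are $(1-\theta)N$ unpinned spins. The sensitivity of $W$ in the pinned system has average
\[
\E_S\sum_{j\notin S}I(W;X_j\mid X_{-j})=(1-\theta)D(W).
\]
Substituting into \eqref{eq:russo} gives
\[
\Phi'(\theta)\le\frac N{\delta B}\Big(\frac3\theta+4\Big)+e^{4B/\delta}D(W).
\]
Integrate over $[1/B,1]$ and add $\Phi(1/B)\le N\log2/B$. For every $B\ge1$ we obtain
\begin{equation}\label{eq:final}
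I(W;X)\le\frac{5\log(eB)}{\delta B}N+e^{4B/\delta}D(W).
\end{equation}

Now take $B=\frac\delta4\log(K/2)$, so that $2e^{4B/\delta}=K$. Since $K\ge16$ and $\delta\le\frac12$, we have $B\ge\frac{3\delta}{16}\log K$ and $eB\le\log K$. If $B\ge1$, then twice \eqref{eq:final} implies $\II(\eps_K,K)$. If $B<1$, then $\eps_K>2\log2$, and $\II(\eps_K,K)$ holds because $I(W;X)\le N\log2$.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Absence of shattering}

\begin{corollary}\label{cor:shatter}
Let $\mu$ on $[q]^N$ satisfy $\II(\eps,K)$. Let $A_1,\dots,A_m$ be disjoint sets with $\mu(A_a)\le e^{-cN}$ and $Q(A_a,A_a^c)\le\eta\,\mu(A_a)$, where $c,\eta>0$. Then
\[
\sum_a\mu(A_a)\le\frac{\eps+K\sqrt{2q\eta}}{2c}.
\]
For a $\delta$-ferromagnet and $\eta\le16^{-4}$, the total mass is therefore $O\Big(\dfrac{\log\log(1/\eta)}{c\,\delta^2\log(1/\eta)}\Big)$.
\end{corollary}

\begin{proof}
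Add the complement of $\bigcup_aA_a$ to form a partition. It has $\gamma\le2\eta$ and entropy at least $cN\sum_a\mu(A_a)$. Apply $\II(\eps,K)$ and Lemma \ref{lem:flux}. For the last claim, use Theorem \ref{thm:main} with $K=\eta^{-1/4}$.
\end{proof}

\subsection{Mixing from a short list of initial states}

\begin{corollary}\label{cor:forget}
Let $\mu$ on $[q]^N$ satisfy $\II(\eps,K)$ with $K\ge2$, and let $(X^t)$ be its stationary Glauber dynamics. Then
\[
I(X^0;X^t)\le\Big(\frac\eps2+e^{-2t/(KN)}\log q\Big)N .
\]
For a $\delta$-ferromagnet and $t\ge sN$ with $s\ge256$, this gives $I(X^0;X^t)=O\big(N\log\log s/(\delta^2\log s)\big)$.

Moreover, whenever $I(X^0;X^t)+1\le\eta^2N$, there is a list of $\lceil Ne^{\eta N}\rceil$ configurations such that the dynamics started from a uniformly random entry is within $2\eta$ of $\mu$ in total variation at time $t$.
\end{corollary}

\begin{proof}
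Regard $W=X^0$ as a label for $X^t\sim\mu$, and write $I_t=I(W;X^t)$. If the next update is at $j$, then $X^{t+1}$ depends on $W$ only through $X^t_{-j}$. Hence
\[
I_{t+1}\le\frac1N\sum_jI(W;X^t_{-j})=I_t-\frac{D(W)}N\le I_t-\frac2{KN}\Big(I_t-\frac{\eps N}2\Big).
\]
Iterating from $I_0\le N\log q$ gives the first bound. For the second, take $K=\sqrt s$ in Theorem \ref{thm:main}. The last statement is Lemma \ref{lem:cover}, since here $\mu_w=P^t(w,\cdot)$.
\end{proof}

\subsection{Arbitrary external fields and the Potts model}

Write $\osc(f)=\max f-\min f$. For an Ising Hamiltonian $F$ with spins $\pm1$ and couplings $J_{ij}\ge0$, we have $\osc(\partial_jF)=4\sum_iJ_{ij}$, whatever the external fields are.

\begin{theorem}\label{thm:ext}
For each of the following families and every $\eps>0$, there is a $K$ such that all members of the family satisfy $\II(\eps,K)$.
\begin{enumerate}[label=(\alph*)]
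\item For fixed $J$, the measures $\mu\propto e^F$ on $\{0,1\}^N$ with $F$ supermodular and $\sum_j\osc(\partial_jF)\le JN$.
\item For fixed $q\ge2$, $\beta>0$, and $\Delta\ge1$, the Potts measures $\mu(x)\propto\exp\big(\beta\sum_{uv}\mathbf 1\{x_u=x_v\}\big)$ on $[q]^N$, where the sum is over the edges of a graph of maximum degree at most $\Delta$.
\end{enumerate}
Thus Theorem \ref{thm:soft} and Corollaries \ref{cor:shatter} and \ref{cor:forget} apply to both families, and Theorem \ref{thm:hard} applies to (b).
\end{theorem}

\begin{proof}[Proof of (a)]
Fix $R\ge1$. Let $S$ be the set of $j$ for which $\osc(\partial_jF)>R$ or $\max|\partial_jF|>2R$. At most $JN/R$ coordinates satisfy the first condition. For any other $j\in S$, the function $\partial_jF$ has constant sign and absolute value greater than $R$, so $X_j$ takes one value with probability at least $1-e^{-R}$. Hence $H(X_S)\le\eps N/4$ when $R$ is large in terms of $J$ and $\eps$.

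Given $X_S$, the remaining spins form a $\delta$-ferromagnet with $\delta=1/(1+e^{2R})$. Applying Theorem \ref{thm:main} to these pinnings and averaging,
\[
2I(W;X)\le2H(X_S)+2I(W;X\mid X_S)\le(\eps/2+\eps_K)N+K\,D(W).
\]
It remains to choose $K$ with $\eps_K\le\eps/2$.
\end{proof}

\begin{proof}[Proof of (b)]
We use the Edwards--Sokal coupling \cite{Gri}. Given $(X,W)$, open each monochromatic edge independently with probability $p=1-e^{-\beta}$. The resulting edge configuration $\omega$ has the random-cluster law, which is a $\delta$-ferromagnet with $\delta=\min\{1-p,p/q\}$. Given $\omega$, its clusters have independent uniform colors. We have
\[
I(W;X)=I(W;\omega)+I(W;X\mid\omega),
\]
and we bound the two terms separately. Below, $D(W)$ always refers to the spins.

\emph{Step 1: information in small balls.} Fix an integer $b\ge1$, and let $A_v$ be the ball of radius $b$ about the vertex $v$. Given the spins outside $A_v$, the spins inside have a density with respect to the uniform measure which is bounded above and below in terms of $b,q,\beta,\Delta$. By the Holley--Stroock perturbation argument \cite{HS,CMT}, they satisfy approximate tensorization with a constant depending only on these parameters. Lemma \ref{lem:AT} then gives
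\begin{equation}\label{eq:balls}
\sum_vI(W;X\mid X_{A_v^c})\le C_b\,D(W),\qquad C_b=C_b(q,\beta,\Delta).
\end{equation}

We will combine this with the following observation. Let $\cG$ be a $\sigma$-field generated by functions of $(X,\omega)$, and let $E\in\cG$ be an event on which $\cG$ determines $X_{A_v^c}$. Then
\begin{equation}\label{eq:local}
\text{the contribution of $E$ to }I(W;X,\omega\mid\cG)\text{ is at most }I(W;X\mid X_{A_v^c}).
\end{equation}
Indeed, on an atom of $\cG$ the conditional information is the minimum, over distributions $\rho$, of the conditional mean of $\KL(\P[W\in\cdot\mid X]\,\|\,\rho)$. On atoms inside $E$ we may take $\rho=\P[W\in\cdot\mid X_{A_v^c}]$.

\emph{Step 2: the colors.} Given $\omega$, the colors form a product measure. So the information in $W$ about them is at most the sum, over clusters, of the information about one color given all the others. There are at most $N/b$ clusters with more than $b$ vertices. Any other cluster lies in $A_v$ for each of its vertices $v$. By \eqref{eq:local} and \eqref{eq:balls},
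\begin{equation}\label{eq:colors}
I(W;X\mid\omega)\le\frac{N\log q}b+C_b\,D(W).
\end{equation}

\emph{Step 3: sensitivity to edges.} For an edge $e=uv$, condition on $\omega_{-e}$, and let $C_u$ and $C_v$ be the clusters of $u$ and $v$ in $\omega_{-e}$. There are three cases.

If $C_u=C_v$, then $\omega_e$ is independent of $(X,W)$, and there is no contribution to $I(W;\omega_e\mid\omega_{-e})$.

If $C_u\ne C_v$ and $|C_v|\le b$, then the spins outside $C_v$ are independent of $\omega_e$. Conditioning on them can therefore only increase the information between $W$ and $\omega_e$. By \eqref{eq:local}, this case contributes at most $I(W;X\mid X_{A_v^c})$. The same holds with $u$ and $v$ exchanged.

The remaining case is the event $\cT_e$ that $C_u\ne C_v$ and both have more than $b$ vertices. There we bound the information by $1$. Summing over edges,
\begin{equation}\label{eq:edges}
\sum_eI(W;\omega_e\mid\omega_{-e})\le\Delta C_b\,D(W)+\sum_e\P[\cT_e].
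\end{equation}

\emph{Step 4: two large clusters rarely meet.} We use the argument of Aizenman, Kesten, and Newman \cite{AKN}; see also \cite{Hut}. Given $X$, the configuration $\omega$ is Bernoulli percolation on the monochromatic edges. For a cluster $C$, let $\Lambda(C)$ be the sum of $p-\omega_e$ over monochromatic edges with an endpoint in $C$. Let $\psi(C)=\min\{|C|/b,1\}$ and $\Sigma=\sum_C\psi(C)\Lambda(C)$.

Given $X$ and $\omega_{-e}$, the terms of $\Sigma$ coming from a monochromatic edge $e$ have mean zero if $C_u=C_v$. Otherwise their mean is
\[
p(1-p)\big(\psi(C_u)+\psi(C_v)-\psi(C_u\cup C_v)\big)\ge p(1-p)\mathbf 1_{\cT_e}.
\]
Every edge is monochromatic with probability at least $1/q$ given $\omega$. So $\E\Sigma\ge\frac{p(1-p)}q\sum_e\P[\cT_e]$.

We can also write $\Sigma=\sum_v\Lambda(C(v))/\max\{b,|C(v)|\}$, where $C(v)$ is the cluster of $v$ in $\omega$. Exploring $C(v)$ one edge at a time expresses $\Lambda(C(v))$ as the value of a centered random walk $(\xi_n)$, with step variance at most $\frac14$, at a time $n\le\Delta|C(v)|$. By Doob's inequality on dyadic intervals,
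\[
\E\frac{|\Lambda(C(v))|}{\max\{b,|C(v)|\}}\le\Delta\,\E\sup_n\frac{|\xi_n|}{\max\{b,n\}}\le\Delta\sum_{l\ge0}\frac{\sqrt{2^{l+1}b}}{2^lb}\le\frac{5\Delta}{\sqrt b}.
\]
Thus $\sum_e\P[\cT_e]\le C'N/\sqrt b$, where $C'=5q\Delta/(p(1-p))$.

\emph{Step 5: conclusion.} Apply Theorem \ref{thm:main} with a parameter $K'$ to $\omega$, which has at most $\Delta N$ coordinates. With \eqref{eq:colors} and \eqref{eq:edges} this gives
\[
2I(W;X)\le\Big(\Delta\eps_{K'}+\frac{C'K'}{\sqrt b}+\frac{2\log q}b\Big)N+(\Delta K'+2)\,C_b\,D(W).
\]
Choose first $K'$ and then $b$ so that the coefficient of $N$ is at most $\eps$.
\end{proof}

\subsection{Sharpness}

\begin{proposition}\label{prop:sharp}
\begin{enumerate}[label=(\alph*)]
\item There is an absolute constant $c>0$ with the following property. For every $K\ge16$ and infinitely many $N$, there is a $\frac14$-ferromagnet on $\{0,1\}^N$ whose decompositions into $\AT(K)$ components all have $I(W;X)\ge cN/\log K$.
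\item There are measures on $\{0,1\}^N$, with all conditional probabilities of single spins in $[\frac1{16},\frac{15}{16}]$, whose decompositions into $\AT(e^{o(N)})$ components all have $I(W;X)\ge N/8-o(N)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that every $\mu_w$ satisfies $\AT(K)$, and let $V$ be a function of $X$. By Lemma \ref{lem:AT}, $H(V\mid W)\le K\sum_jH(V\mid X_{-j},W)\le K\,D(V)$. Therefore
\begin{equation}\label{eq:lower}
I(W;X)\ge I(W;V)\ge H(V)-K\,D(V).
\end{equation}

For (a), choose an odd $s=O(\log K)$ with $K(3/4)^{(s-1)/2}\le1/(2s)$, and let $N$ be a multiple of $s$. Take $N/s$ independent blocks of $s$ spins. In each block, a fair coin decides whether the spins are independent with mean $\frac14$ or with mean $\frac34$. A block configuration with $k$ ones has weight proportional to $3^k+3^{s-k}$. This is log-convex in $k$, so the measure is a $\frac14$-ferromagnet.

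Let $V$ list the majorities of the blocks, so that $H(V)=\frac Ns\log2$. A spin affects $V$ only when the other spins of its block are tied, which has probability at most $(3/4)^{(s-1)/2}$. So \eqref{eq:lower} gives $I(W;X)\ge\frac N{2s}\log2$.

For (b), choose greedily a code in $\{0,1\}^N$ with minimum distance at least $N/4$. By Hoeffding's bound on the volume of a Hamming ball, it has at least $e^{N/8}$ words. Let $X$ be a uniform codeword with each bit flipped independently with probability $\frac1{16}$, and let $V$ be the nearest codeword, with a fixed rule for ties. Except with probability $e^{-\Omega(N)}$, fewer than $N/8-1$ bits are flipped. In that case $V$ is the original codeword and no single flip changes it. So $H(V)\ge N/8-o(N)$ and $D(V)\le e^{-\Omega(N)}$, and \eqref{eq:lower} finishes the proof.
\end{proof}

Part (b) shows that Theorem \ref{thm:main} fails without the lattice condition. Part (a) leaves a gap of a factor $\log\log K$, which enters our proof through the integral $\int_{1/B}^1d\theta/\theta$. We do not know whether this factor can be removed.

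\end{document}
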